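\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Rate of convergence in first-passage percolation]{Subdiffusive rate of convergence\\ and equality of the fluctuation exponents\\ in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider first-passage percolation on $\Z^d$, $d\ge2$, with i.i.d. weights, and make no assumption on the limit shape. We first show that, with high probability, every long path contains vertices that are cheaply connected to a deterministic net. Combining this with Burago's cutting lemma, we prove that the expected passage time is superadditive up to an error of the size of the random fluctuation, with no logarithmic loss. It follows that the expected passage time to $x$ differs from the time constant by $O(\sqrt{|x|/\log|x|})$. We also prove the relation $\gamma=\chi$ between the upper exponents of the nonrandom and the random fluctuations.
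\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the speed at which a random metric on $\Z^d$, $d\ge2$, approaches its homogenized limit. Give the nearest-neighbor edges independent weights, each distributed as a random variable $\omega\ge0$. The time $T(\pi)$ of a lattice path $\pi$ is the sum of the weights along it, and
\[
T(x,y):=\inf\{T(\pi)\mid \pi\ \text{is a path from $x$ to $y$}\},\qquad h(x):=\E T(0,x).
\]
The following assumptions are in force in the \textit{whole} paper:
\begin{itemize}
\item[(A1)] $\PP(\omega=0)<p_c$, where $p_c$ is the critical probability of bond percolation on $\Z^d$,
\item[(A2)] $\E\omega^2<\infty$.
\end{itemize}
Some statements need one of the stronger conditions
\begin{itemize}
\item[(A3)] $\E[\omega^2\log(1+\omega)]<\infty$,
\item[(A4)] $\E\omega^p<\infty$ for all $p\ge1$.
\end{itemize}
The \textit{time constant} $\mu(x):=\lim_{k\to\infty}h(kx)/k$ extends to a norm on $\R^d$, and $\mu\le h$. The error splits as
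\[
T(0,x)-\mu(x)=\big(T(0,x)-h(x)\big)+\big(h(x)-\mu(x)\big).
\]
The two terms are called the \textit{random} and the \textit{nonrandom fluctuation}. Their upper exponents are
\begin{align*}
\chi_p&:=\inf\Big\{a>0\ \Big|\ \sup_{x\ne0}|x|^{-a}\|T(0,x)-h(x)\|_{L^p}<\infty\Big\}\qquad(p\ge1),\\
\gamma&:=\inf\Big\{a>0\ \Big|\ \sup_{x\ne0}|x|^{-a}\big(h(x)-\mu(x)\big)<\infty\Big\}.
\end{align*}
The two fluctuations are expected to have the same order. See \cite[Chapter 3]{ADH2} for an account of this problem.

For the random fluctuation, Kesten \cite{K2} proved (see also \cite[Chapter 3]{ADH2}) that
\begin{equation}\label{eq:kesten}
\Var T(0,x)\le C|x|.
\end{equation}
Benjamini, Kalai and Schramm \cite{BKS} discovered that the variance is in fact sublinear. After an extension in \cite{BR}, Damron, Hanson and Sosoe \cite{DHS2} showed under (A1) and (A3) that
\begin{equation}\label{eq:bks}
\Var T(0,x)\le C\frac{|x|}{\log|x|}\qquad\text{for}\ |x|\ge2.
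\end{equation}
The bounds for the nonrandom fluctuation have stayed above the diffusive scale. Improving on \cite{K2}, Alexander \cite{A} obtained $O(|x|^{1/2}\log|x|)$ for weights with an exponential moment. The best general bound known to us is
\begin{equation}\label{eq:dk}
h(x)-\mu(x)\le C\sqrt{|x|\log|x|}\qquad\text{for}\ |x|\ge2.
\end{equation}
It is due to Tessera \cite{Te} and, under conditions implied by (A1)--(A2), to Damron and Kubota \cite{DK}. These arguments take a union bound over polynomially many endpoints. For this reason, even the exponential concentration at scale $\sqrt{|x|/\log|x|}$ proved in \cite{DHS1} only gives \eqref{eq:dk} again. For the point-to-plane free energy of directed polymers of length $n$, Alexander and Zygouras \cite{AZ} reached $O(\sqrt{n/\log n}\,\log\log n)$ by coarse-graining the endpoints.

The relation $\gamma=\chi$ has been available on the lattice under unproved hypotheses. Alexander's method bounds $\gamma$ by the exponent of \textit{exponential} concentration, see \cite{Ch}. Auffinger, Damron and Hanson \cite{ADH1} proved $\gamma\ge\chi$ assuming that the fluctuation exponent exists in a suitable sense, and obtained equality if it exists in a strong sense. For a class of rotationally invariant planar models, whose limit shape is a disc, Basu, Sidoravicius and Sly \cite{BSS} bounded the nonrandom fluctuation by the standard deviation and proved concentration at that scale.

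A similar logarithm once appeared in the periodic homogenization of convex Hamilton--Jacobi equations. Cooperman \cite{Co} derived a rate with a logarithmic loss from Alexander's theorem, and Tran and Yu \cite{TY} obtained the optimal rate from a cutting lemma of Burago \cite{B}. Their method was carried to perforated domains in \cite{HJMT}, and to Neumann type conditions by Mitake and Ni \cite{MN}, whose paper is our starting point. There, a minimizing curve is cut into boundedly many pieces, which are translated and reconnected at bounded cost. This makes the metric function superadditive up to a constant. We carry out this surgery in a random medium.

We call $\sigma:[1,\infty)\to[1,\infty)$ \textit{admissible} if $\sigma(1)=1$ and, for some $0<\alpha\le\beta<1$,
\[
\lambda^\alpha\sigma(r)\le\sigma(\lambda r)\le\lambda^\beta\sigma(r)\qquad\text{for all}\ \lambda,r\ge1.
\]
Our first result needs only a bound in $L^1$ on the random fluctuation.

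\begin{thm}\label{thm:transfer}
Assume {\rm(A1)--(A2)}. Let $\sigma$ be admissible, and suppose that
\begin{equation}\label{eq:hyp}
\E|T(0,x)-h(x)|\le C_0\sigma(|x|)\qquad\text{for all}\ x\in\Z^d\setminus\{0\}.
\end{equation}
Then there is $C>0$, depending only on $d,\alpha,\beta,C_0$ and the law of $\omega$, such that
\[
0\le h(x)-\mu(x)\le C\sigma(|x|)\qquad\text{for all}\ x\in\Z^d\setminus\{0\}.
\]
\end{thm}

Together with the variance bounds, it improves \eqref{eq:dk} in every direction and every dimension.

\begin{thm}\label{thm:rate}
Assume {\rm(A1)--(A2)}.
\begin{enumerate}
\item[{\rm(i)}] There is $C>0$ such that $h(x)-\mu(x)\le C\sqrt{|x|}$ for all $x\in\Z^d$.
\item[{\rm(ii)}] If {\rm(A3)} holds, there is $C>0$ such that, for all $x\in\Z^d$ with $|x|\ge2$,
\[
h(x)-\mu(x)\le\|T(0,x)-\mu(x)\|_{L^2}\le C\sqrt{\frac{|x|}{\log|x|}}.
\]
\end{enumerate}
\end{thm}

In particular, under (A3), $(T(0,x)-\mu(x))/\sqrt{|x|}\to0$ in $L^2$ as $|x|\to\infty$. The last result shows that Theorem \ref{thm:transfer} is sharp at the level of exponents.

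\begin{thm}\label{thm:exp}
Assume {\rm(A1)--(A2)}.
\begin{enumerate}
\item[{\rm(i)}] If {\rm(A3)} holds, then $\gamma=\chi_1$.
\item[{\rm(ii)}] If {\rm(A4)} holds, then $\gamma=\chi_p$ for every $p\in[1,\infty)$. In particular, $\gamma$ equals the variance exponent $\chi_2$.
\end{enumerate}
\end{thm}

The exponents here are upper exponents, taken over all directions. We do not prove that they exist as limits, or that they are smaller than $1/2$.

The obstacle to the surgery of \cite{MN} is that only $h$, and not $T$, is translation invariant, while the cut points depend on the weights. We move the cut points to a deterministic set of \textit{bounded} cardinality, in two steps.

First, the period cell is replaced by convex bodies adapted to the norm $\mu$, in the spirit of the Macbeath regions of convex geometry. Their covering numbers are bounded whatever the limit shape is. The idea of adapting a coarse-graining to the set of efficient increments comes from \cite{AZ}.

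Second, the connecting curves are replaced by what we call gates. Proposition \ref{prop:gate} shows that long paths contain gates. Its proof is a renormalization of the usual form $q\mapsto Cq^2$, in which gates at one scale confine geodesics at the next scale, and confined geodesics produce new gates. The cost of a gate involves the unknown nonrandom fluctuation, but only at a smaller scale, so it can be absorbed.

\bigskip
\noindent\textbf{Notation.}
We write $|x|$ for the $\ell^1$ norm. For $z\in\R^d$, $[z]$ is the lattice point with $z-[z]\in[0,1)^d$. A path is a finite sequence of neighboring vertices, and it lies in a set if all its vertices do. A geodesic is a self-avoiding path that attains $T(x,y)$. The value of $C$ may change from line to line.

\bigskip
\noindent\textbf{Organization.}
Section \ref{sec:metric} introduces the metric function and the adapted norms. Gates are constructed in Section \ref{sec:gate}, and superadditivity is proved in Section \ref{sec:super}. Theorems \ref{thm:transfer} and \ref{thm:rate} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:exp} in Section \ref{sec:exp}.

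\section{Metric functions and adapted norms}\label{sec:metric}

We use the shape theorem \cite{CD,K1}: under (A1)--(A2), $\mu$ is a norm and, almost surely, $T(0,y)/\mu(y)\to1$ as $|y|\to\infty$. In particular, geodesics exist almost surely.

In Sections \ref{sec:metric}--\ref{sec:super}, $\sigma$ is admissible, \eqref{eq:hyp} holds, and we assume in addition that
\[
M:=\sup_{x\ne0}\frac{h(x)-\mu(x)}{\sigma(|x|)}<\infty.
\]
Fix $u\in\R^d$ with $\mu(u)=1$, and a linear function $\ell$ with $|\ell|\le\mu$ and $\ell(u)=1$. For a path $\pi$ from $v$ to $v'$, set
\[
\tau(\pi):=T(\pi)-\ell(v'-v),\qquad \tau(v,v'):=T(v,v')-\ell(v'-v).
\]
Then $\tau$ satisfies the triangle inequality and is additive along geodesics.

\begin{defn}
The metric function $m:\Z^d\to\R$ and the excess $e:\R^d\to\R$ are
\[
m(y):=\E\tau(0,y)=h(y)-\ell(y),\qquad e(y):=\mu(y)-\ell(y).
\]
\end{defn}

Both functions are subadditive, and $0\le e\le m$ on $\Z^d$. The excess is positively homogeneous, $e\le2\mu$ and $e(u)=0$. We also fix a parameter
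\[
A\ge\max\{M,A_*\},\qquad A_*:=4+200\max_{z\in[-1,1]^d}\mu(z),
\]
and put $s(r):=A\sigma(r)$. Unless stated otherwise, constants depend only on $d,\alpha,\beta,C_0$ and the law of $\omega$. They \textit{never} depend on $u$, $\ell$, $A$ or $M$.

\begin{defn}
For $r,s>0$, let
\[
K(r,s):=\{z\in\R^d\mid e(ru+z)+e(ru-z)\le s\}.
\]
For $r\ge1$, let $K_r:=K(r,s(r))$, and let $\|\cdot\|_r$ be the norm with unit ball $K_r$.
\end{defn}

The set $K(r,s)$ is closed, convex and symmetric. It is given by the condition $\mu(ru+z)+\mu(ru-z)\le2r+s$, so
\begin{equation}\label{eq:incl}
\{\mu\le s/2\}\subset K(r,s)\subset\{\mu\le r+s/2\}.
\end{equation}
Hence $\|\cdot\|_r$ is indeed a norm.

\begin{lem}\label{lem:norm}
Let $R\ge r\ge1$ and $y,y',z\in\R^d$.
\begin{enumerate}
\item[{\rm(i)}] $\|ru\|_r\le1$. If $z\in[-1,1]^d$, then $\|z\|_r\le\frac1{100}$ and $e(z)\le\frac{s(r)}{100}$.
\item[{\rm(ii)}] $\frac rR\|z\|_r\le\|z\|_R\le(\frac rR)^\alpha\|z\|_r$.
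\item[{\rm(iii)}] If $k\ge0$ and $\|z\|_r\le k$, then $e(kru+z)\le ks(r)$.
\item[{\rm(iv)}] $\|y\|_r\le2\|y+y'\|_r+\big(e(y)+e(y')\big)/s(r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $e(u)=0$, \eqref{eq:incl} and $s(r)\ge A_*$. Part (iii) follows from $e\ge0$ and homogeneity.

We have $K(\lambda r,\lambda s)=\lambda K(r,s)$. Also, $K(r,s)$ increases with $s$, and with $r$ because $e(z+tu)\le e(z)$ for $t\ge0$. Since $s(R)\le\frac Rrs(r)$, we get $K_R\subset\frac RrK_r$. For $\lambda=(r/R)^\alpha$ we have $\lambda R\ge r$ and $\lambda s(R)\ge s(r)$, so $K_r\subset\lambda K_R$. This is (ii).

For (iv), put $s:=s(r)$, $k:=\|y+y'\|_r$ and $\lambda:=k+(e(y)+e(y'))/s$. If $k=0$, then $e(y)+e(y')=2\mu(y)$, and the claim follows from \eqref{eq:incl}. If $k>0$, then (iii) gives
\[
e(y)+e(kru-y)\le e(y)+e(y')+e(kru-y-y')\le\lambda s.
\]
Thus $y-\frac k2ru\in K(\frac k2r,\lambda s)\subset\lambda K_r$, and $\|y\|_r\le\frac k2+\lambda$.
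\end{proof}

\begin{lem}\label{lem:mom}
There is $C_1\ge1$ such that, for $r,k\ge1$ and $y\in\Z^d$ with $\|y\|_r\le k$,
\[
m(y)\le e(y)+C_1ks(r),\qquad \E|\tau(0,y)-m(y)|\le C_1kA^{\beta-1}s(r).
\]
\end{lem}

\begin{proof}
Let $s:=s(r)$ and $y\ne0$. By \eqref{eq:incl}, $|y|\le Ck\max\{r,s\}$. If $s\le r$, then $\sigma(|y|)\le Ck\sigma(r)=Cks/A$. Both claims then follow from $M\le A$ and \eqref{eq:hyp}. If $s>r$, then $m(y)-e(y)\le h(y)\le|y|\E\omega\le Cks$. Moreover, $\sigma(|y|)\le Cks^\beta\le CkA^{\beta-1}s$, since $s\ge A$.
\end{proof}

\section{Gates and confinement of geodesics}\label{sec:gate}

Choose $C_*$ such that, for every $A\ge1$, any two lattice points of $\{\mu\le A\}$ are joined by a self-avoiding path in $\{\mu\le C_*A\}$ with at most $C_*A$ edges. Set
\[
B:=5+8C_1+2C_*(1+\E\omega),\qquad D:=B+27,
\]
and fix an integer $L$ with $L^\alpha\ge100D$. Then, for $r\ge1$,
\begin{equation}\label{eq:L}
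\|\cdot\|_{Lr}\le\frac{\|\cdot\|_r}{100D},\qquad Bs(r)\le s(Lr).
\end{equation}
We write $b_r:=[3ru]$, so that $\|b_r\|_r\le4$.

\begin{defn}
Let $r\ge1$ and $w\in\Z^d$.
\begin{enumerate}
\item[{\rm(i)}] A vertex $c$ is an $r$-gate of $w$ if there are a path from $w-b_r$ to $c$ and a path from $c$ to $w+b_r$, both lying in $w+DK_r$ and both with $\tau\le Bs(r)$.
\item[{\rm(ii)}] The vertex $w$ is $r$-good if every path from $w+K_r$ to the complement of $w+2K_r$ contains an $r$-gate of $w$.
\end{enumerate}
We denote by $q(r)$ the probability that $w$ is not $r$-good.
\end{defn}

The number $q(r)$ does not depend on $w$. Whether $w$ is $r$-good is determined by the weights of the edges with both ends in $w+DK_r$.

For $R\ge r$, fix a maximal set $\cN(r,R)\subset\Z^d\cap DK_R$ whose points have mutual $\|\cdot\|_r$-distances greater than $1$. The sets $w+K_r$, $w\in\cN(r,R)$, cover $\Z^d\cap DK_R$. The sets $w+\frac12K_r$ are disjoint and lie in $(\frac{DR}r+\frac12)K_r$, so
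\begin{equation}\label{eq:net}
\#\cN(r,R)\le(2DR/r+1)^d.
\end{equation}

\begin{lem}\label{lem:cross}
Let $r\ge1$, $R=Lr$ and $1\le k\le D-1$. With probability at least $1-Cq(r)^2$, every path from $kK_R$ to the complement of $(k+1)K_R$ contains an $r$-gate of some $w\in\cN(r,R)$ with $k\le\|w\|_R\le k+1$.
\end{lem}

\begin{proof}
By independence and \eqref{eq:net}, the following holds with probability at least $1-Cq(r)^2$: among any two points of $\cN(r,R)$ at $\|\cdot\|_r$-distance greater than $2D$, one is $r$-good. We work on this event.

Each step of a path changes $\|\cdot\|_R$ by at most $\frac1{100}$. A path as in the statement therefore has vertices $z_1,z_2$ whose $\|\cdot\|_R$-norms are within $\frac1{100}$ of $k+\frac14$ and $k+\frac34$, respectively. Take $w_i\in\cN(r,R)$ with $z_i\in w_i+K_r$. By \eqref{eq:L}, we have $\|w_i\|_R\ge k$, $w_i+2K_r\subset(k+1)K_R$, and $\|w_1-w_2\|_r>2D$. So some $w_i$ is $r$-good, and the part of the path after $z_i$ contains an $r$-gate of $w_i$.
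\end{proof}

The next lemma takes the place of a curvature assumption on the limit shape.

\begin{lem}\label{lem:conf}
Let $r\ge1$ and $R=Lr$. Let $v,v'\in\Z^d\cap4K_R$ satisfy $e(v'-v)\le3s(R)$. With probability at least $1-C(q(r)^2+A^{\beta-1})$, we have $\tau(v,v')\le(B-1)s(R)$, and every geodesic from $v$ to $v'$ lies in $DK_R$.
\end{lem}

\begin{proof}
Put $s:=s(R)$. Consider the pairs $(v,v')$, $(v,w+b_r)$ and $(w-b_r,v')$ with $w\in\cN(r,R)$. By \eqref{eq:net}, Lemma \ref{lem:mom} and Markov's inequality, with probability at least $1-CA^{\beta-1}$ the value of $\tau$ at each of these pairs is within $s$ of its mean. We work on this event and on that of Lemma \ref{lem:cross} with $k=D-1$. By Lemma \ref{lem:mom},
\[
\tau(v,v')\le(4+8C_1)s\le(B-1)s.
\]

Suppose that a geodesic from $v$ to $v'$ leaves $DK_R$. Then it contains an $r$-gate $c$ of some $w\in\cN(r,R)$ with $\|w\|_R\ge D-1$. Put $y:=w+b_r-v$ and $y':=v'-w+b_r$. Using $e\le m$ and \eqref{eq:L}, we obtain
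\begin{align*}
e(y)+e(y')&\le\tau(v,w+b_r)+\tau(w-b_r,v')+2s\\
&\le\tau(v,c)+\tau(c,v')+2Bs(r)+2s\le(B+3)s.
\end{align*}
Since $\|b_r\|_R\le\frac1{100}$, we have $\|y+y'\|_R\le9$. Lemma \ref{lem:norm} (iv) now gives $\|y\|_R\le B+21$. On the other hand, $\|y\|_R\ge D-5-\frac1{100}>B+21$, a contradiction.
\end{proof}

\begin{prop}\label{prop:gate}
\begin{enumerate}
\item[{\rm(i)}] For every $\kappa>0$ there is $A_0(\kappa)$ such that, if $A\ge A_0(\kappa)$, then $q(L^j)\le\kappa$ for all integers $j\ge0$.
\item[{\rm(ii)}] If {\rm(A4)} holds, then $q(L^j)\le CA^{\beta-1}$ for all integers $j\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that, for some $C_2\ge1$,
\begin{equation}\label{eq:rec}
q(Lr)\le C_2\big(q(r)^2+A^{\beta-1}\big)\qquad\text{for all}\ r\ge1.
\end{equation}
Let $R=Lr$. For $w\in\cN(r,R)\cap2K_R$, consider the pairs $(-b_R,w-b_r)$ and $(w+b_r,b_R)$. Their points lie in $4K_R$, and their increments have the form $3Ru+z$ with $\|z\|_R\le3$. By Lemma \ref{lem:norm} (iii), they satisfy the hypothesis of Lemma \ref{lem:conf}. Outside an event of probability $C(q(r)^2+A^{\beta-1})$, the conclusion of that lemma holds for all these pairs, and that of Lemma \ref{lem:cross} holds with $k=1$.

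Any path from $K_R$ to the complement of $2K_R$ then contains an $r$-gate $c$ of some such $w$. Follow a geodesic from $-b_R$ to $w-b_r$, and then the path from $w-b_r$ to $c$ provided by the gate. The resulting path lies in $DK_R$, because $w+DK_r\subset3K_R$. It satisfies $\tau\le(B-1)s(R)+Bs(r)\le Bs(R)$. A path from $c$ to $b_R$ is built in the same way. So $c$ is an $R$-gate of $0$, and \eqref{eq:rec} follows.

Next we estimate $q(1)$. We have $s(1)=A$, $\mu(b_1)\le A$ and $\{\mu\le A/2\}\subset K_1\subset\{\mu\le A\}$. By the shape theorem, the probability that
\[
|T(v,y)-\mu(y-v)|\le\tfrac12\max\{\mu(y-v),A\}\qquad\text{for}\ v=\pm b_1\ \text{and all}\ y\in\Z^d
\]
tends to $1$ as $A\to\infty$, uniformly in $u$. On this event, let $c\in\Z^d\cap K_1$ and $v=\pm b_1$. Then $T(v,c)\le3A$, so every vertex $y$ of a geodesic between $v$ and $c$ has $\mu(y-v)\le6A$. This geodesic lies in $14K_1$ and has $\tau\le5A$ in either direction. Thus every such $c$ is a $1$-gate of $0$, and $q(1)\to0$ as $A\to\infty$.

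Under (A4), join $\pm b_1$ to each $c\in\Z^d\cap K_1$ by a fixed path as in the definition of $C_*$. These paths lie in $2C_*K_1\subset DK_1$, and there are at most $CA^d$ of them. By Rosenthal's inequality, for every $p$ each has $T\le C_*A(1+\E\omega)$, and hence $\tau\le BA$, outside an event of probability $C(p)A^{-p}$. So $q(1)\le1/A$ for large $A$.

If $q(1)\le\kappa\le1/(2C_2)$ and $2C_2A^{\beta-1}\le\kappa$, then \eqref{eq:rec} gives $q(L^j)\le\kappa$ by induction. This proves (i). For (ii), take $\kappa=2C_2A^{\beta-1}$ when $A$ is large, and enlarge $C$ to cover the other values of $A$.
\end{proof}

\section{Superadditivity}\label{sec:super}

We use Burago's cutting lemma in the following form.

\begin{lem}[{\cite[Lemma 2]{B}, \cite[Lemma 2.1]{TY}}]\label{lem:burago}
Let $\eta:[0,S]\to\R^d$ be continuous. There are $k\le d+2$, times $0=t_0\le t_1\le\dots\le t_k=S$ and a set $I\subset\{1,\dots,k\}$ such that
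\[
\sum_{i\in I}\big(\eta(t_i)-\eta(t_{i-1})\big)=\sum_{i\notin I}\big(\eta(t_i)-\eta(t_{i-1})\big)=\frac{\eta(S)-\eta(0)}2.
\]
\end{lem}

The next proposition is the counterpart of the superadditivity lemma in \cite[Section 4]{MN}. What matters is that $N$ and $C_3$ do not depend on $\nu$.

\begin{prop}\label{prop:super}
There are constants $N,C_3>0$ with the following property. For every integer $\nu\ge1$ there is $A_1(\nu)$ such that, if $A\ge A_1(\nu)$, $r=L^j$ with $j\ge0$, and $0<\rho\le L^\nu r$, then
\[
2m\big([(\rho+Nr)u]\big)\le m\big([2\rho u]\big)+C_3s(r).
\]
\end{prop}

\begin{proof}
Put $R:=L^\nu r$, $s:=s(r)$, $x:=[2\rho u]$ and
\[
\cP:=\{0,x\}\cup\{w\pm b_r\mid w\in\cN(r,R)\}.
\]
Consider the following events:
\begin{itemize}
\item[(a)] every geodesic from $0$ to $x$ lies in $DK_R$;
\item[(b)] every point of $\cN(r,R)$ is $r$-good;
\item[(c)] $|\tau(v,v')-m(v'-v)|\le s$ for all $v,v'\in\cP$.
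\end{itemize}
By Lemma \ref{lem:norm} (i), $x\in4K_R$ and $e(x)\le s(R)$, so Lemma \ref{lem:conf} applies to (a). By \eqref{eq:net}, the cardinalities of $\cN(r,R)$ and $\cP$ are bounded in terms of $\nu$. Also $\cP\subset(D+4)K_R$ and $s(R)\le L^\nu s$. Hence, by Proposition \ref{prop:gate} (i), Lemma \ref{lem:mom} and Markov's inequality, each of the three events has probability at least $\frac34$ when $A\ge A_1(\nu)$. The inequality to be proved is deterministic, so we fix \textit{one} configuration in which geodesics exist and (a)--(c) hold.

Let $\eta:[0,S]\to\R^d$ be a geodesic from $0$ to $x$, which visits its vertices at integer times and is linear in between. Call an integer time \textit{marked} if it is $0$ or $S$, or if $\eta$ is then at an $r$-gate of some $w\in\cN(r,R)$. If $c$ is the vertex at a marked time, there are $c^\pm\in\cP$ with
\begin{equation}\label{eq:cpm}
\tau(c^-,c)\le Bs,\qquad\tau(c,c^+)\le Bs,\qquad\|c^\pm-c\|_r\le D+4.
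\end{equation}
Indeed, take $c^\pm=c$ at the two ends, and $c^\pm=w\pm b_r$ otherwise.

Take $t_0,\dots,t_k$ and $I$ from Lemma \ref{lem:burago}. Let $c_i$ be the vertex at the first marked time in $[t_i,S]$. Then $c_0=0$, $c_k=x$, and the $c_i$ appear in order along $\eta$. We claim that
\begin{equation}\label{eq:move}
\|c_i-\eta(t_i)\|_r\le4.
\end{equation}
By (a), $\eta(\lceil t_i\rceil)\in w+K_r$ for some $w\in\cN(r,R)$. Follow $\eta$ from this time until it reaches a vertex outside $w+2K_r$ or arrives at $x$. By (b), this stretch contains a marked time. Hence $\|c_i-w\|_r\le2+\frac1{100}$, which gives \eqref{eq:move}.

Put $y_i:=c_i^+-c_{i-1}^-$. By (c) and \eqref{eq:cpm},
\[
m(y_i)\le\tau(c_{i-1}^-,c_i^+)+s\le\tau(c_{i-1},c_i)+(2B+1)s.
\]
Summing along the geodesic and using (c) once more, we find
\begin{equation}\label{eq:sum}
\sum_{i=1}^km(y_i)\le m(x)+\big(1+(d+2)(2B+1)\big)s.
\end{equation}

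We now reassemble the pieces. By \eqref{eq:cpm} and \eqref{eq:move}, $y_i$ differs from $\eta(t_i)-\eta(t_{i-1})$ by at most $2D+16$ in the norm $\|\cdot\|_r$. Set
\[
N:=(d+2)(2D+16)+1,\qquad x':=[(\rho+Nr)u].
\]
By the choice of $I$, we have $x'-\sum_{i\in I}y_i=Nru+z$ with $\|z\|_r\le N$. By Lemmas \ref{lem:norm} (iii) and \ref{lem:mom}, the value of $m$ at this lattice vector is at most $N(1+2C_1)s$. Since $m$ is subadditive,
\[
m(x')\le\sum_{i\in I}m(y_i)+N(1+2C_1)s.
\]
The same holds for the complement of $I$. We add the two inequalities and apply \eqref{eq:sum}.
\end{proof}

\section{Proof of Theorems \ref{thm:transfer} and \ref{thm:rate}}\label{sec:proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:transfer}}]
Assume first that $M<\infty$. Let $\nu$ satisfy $L^{\nu-1}\ge2N$, and put $A:=\max\{M,A_*,A_1(\nu)\}$. Fix $u$ and $\ell$ as in Section \ref{sec:metric}, and let $f(t):=m([tu])$.

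For $t\ge L^\nu$, choose $r=L^j$, $j\ge0$, with $L^{\nu-1}r<t\le L^\nu r$. Apply Proposition \ref{prop:super} with $\rho=t-Nr\in[t/2,t]$. With $t':=2\rho\in[t,2t]$ we get
\[
2f(t)\le f(t')+C_3L^{-\alpha(\nu-1)}A\sigma(t).
\]
After $k$ iterations, there is $t^{(k)}\in[t,2^kt]$ with
\[
f(t)\le2^{-k}f(t^{(k)})+C_3L^{-\alpha(\nu-1)}A\sigma(t)\sum_{i\ge0}2^{(\beta-1)i-1}.
\]
The first term tends to $0$ as $k\to\infty$, because $f(t)\le C(1+M)t^\beta$ for $t\ge1$.

If $x\in\Z^d$ and $\mu(x)\ge L^\nu$, we take $t=\mu(x)$ and $u=x/t$, and obtain
\[
h(x)-\mu(x)\le C_4L^{-\alpha(\nu-1)}A\sigma(|x|),
\]
where $C_4$ does not depend on $\nu$. If $\mu(x)<L^\nu$, then $h(x)\le CL^\nu$. Now fix $\nu$ so large that $C_4L^{-\alpha(\nu-1)}\le\frac12$. Then $M\le\max\{A/2,CL^\nu\}$. By the definition of $A$,
\begin{equation}\label{eq:M}
M\le\max\{A_*,A_1(\nu),CL^\nu\}.
\end{equation}
The right side depends only on $d,\alpha,\beta,C_0$ and the law of $\omega$.

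In general, we may increase $\beta$ so that $\beta\ge\frac34$. For $\delta\in(0,1)$, the function $\sigma_\delta(r):=\max\{\sigma(r),\delta r^\beta\}$ is admissible with the same $\alpha,\beta$, and satisfies \eqref{eq:hyp} with the same $C_0$. Its constant $M$ is finite by \eqref{eq:dk}. So \eqref{eq:M} gives $h(x)-\mu(x)\le C\sigma_\delta(|x|)$ with $C$ independent of $\delta$. Letting $\delta\to0$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:rate}}]
For (i), apply Theorem \ref{thm:transfer} with $\sigma(r)=\sqrt r$, using \eqref{eq:kesten}. For (ii), use \eqref{eq:bks} and $\sigma(r)=\sqrt{2r/(2+\log r)}$, which is admissible with $\alpha=\frac14$ and $\beta=\frac12$. The $L^2$ bound follows from
\[
\E\big(T(0,x)-\mu(x)\big)^2=\Var T(0,x)+\big(h(x)-\mu(x)\big)^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{sec:exp}

By Theorem \ref{thm:transfer} and \eqref{eq:kesten}, we have $\gamma\le\chi_1\le\frac12$. Also $\chi_1\le\chi_p$. It remains to prove $\chi_1\le\gamma$ under (A3), and $\chi_p\le\chi_1$ under (A4).

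\subsection{The lower bound for $\gamma$}
The guiding idea is from \cite{ADH1}: a nearly additive passage time must fluctuate diffusively, which \eqref{eq:bks} excludes. To avoid any hypothesis relating different moments, we measure fluctuations by the maximal correlation with a Gaussian variable, a relative of Tanaka's functional \cite{Ta}.

Let $F$ be the standard normal distribution function. For $X\in L^2$ with quantile function $Q_X$, set
\[
\Phi(X):=\int_0^1Q_X(\theta)F^{-1}(\theta)\,d\theta.
\]
By the rearrangement inequality, $\Phi(X)$ is the maximum of $\E[XG]$ over all couplings of $X$ with a standard normal variable $G$. Hence
\begin{equation}\label{eq:phi}
\Phi(X+Y)\le\Phi(X)+\Phi(Y),\quad\Phi(X)\le\sqrt{\Var X},\quad\Phi(X)\le C(p)\|X\|_{L^p}
\end{equation}
for $p>1$.

\begin{lem}\label{lem:phi}
We have $\E|X-\E X|\le C\Phi(X)$. If $X,X'\in L^2$ are nondecreasing functions of the weights and have the same law, then $\Phi(X+X')\ge\sqrt2\,\Phi(X)$.
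\end{lem}

\begin{proof}
For $\theta\in(0,1)$, put
\[
J_X(\theta):=\int_\theta^1(Q_X-\E X)=\min_{t\in\R}\big\{(1-\theta)t+\E(X-\E X-t)_+\big\}.
\]
By Fubini's theorem, $\Phi(X)=\int_\R J_X(F(z))\,dz$. The function $J_X$ is concave, vanishes at $0$ and $1$, and has maximum $\frac12\E|X-\E X|$. So $J_X(\theta)\ge\frac12\min\{\theta,1-\theta\}\E|X-\E X|$, which gives the first claim.

Let $X''$ be an independent copy of $X$. By Harris' inequality, as in \cite{DG},
\[
\E(X+X'-t)_+=\int_\R\PP(X>z,\ X'>t-z)\,dz\ge\E(X+X''-t)_+
\]
for all $t$. The two sums have the same mean. Therefore $J_{X+X'}\ge J_{X+X''}$, and $\Phi(X+X')\ge\Phi(X+X'')$. Take independent optimal couplings $(X,G)$ and $(X'',G'')$. Then
\[
\Phi(X+X'')\ge\E\Big[(X+X'')\frac{G+G''}{\sqrt2}\Big]=\sqrt2\,\Phi(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:exp} (i)}]
We may assume $\gamma<\frac12$. Let $\gamma<a<a'<\frac12$, and put
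\[
Y:=T(0,x)+T(x,2x)-T(0,2x)\ge0.
\]
Then $\E Y\le2(h(x)-\mu(x))\le C|x|^a$ and $\|Y\|_{L^2}\le C|x|$. By interpolation, $\|Y\|_{L^p}\le C|x|^{a'}$ for some $p>1$. Lemma \ref{lem:phi} and \eqref{eq:phi} give
\[
\sqrt2\,\Phi(T(0,x))\le\Phi(T(0,2x))+C|x|^{a'}.
\]
Since $a'<\frac12$, iteration yields
\[
\Phi(T(0,x))\le\big(2^{-k}\Var T(0,2^kx)\big)^{1/2}+C|x|^{a'}
\]
with $C$ independent of $k$. The first term tends to $0$ by \eqref{eq:bks}. Hence $\chi_1\le a'$ by Lemma \ref{lem:phi}, and we let $a'\downarrow\gamma$.
\end{proof}

\subsection{Tail estimates}
From now on, assume (A4). Fix $\alpha\in(\chi_1,1)$, and take $\sigma(r)=r^\alpha$ and $\beta=\alpha$. Then \eqref{eq:hyp} holds, and $M<\infty$ by Theorem \ref{thm:transfer}. Put $r_0:=A^{1/(1-\alpha)}$. Then $s(r_0)=r_0$, and by \eqref{eq:incl},
\begin{equation}\label{eq:r0}
K_r\subset\{\mu\le2r\}\qquad\text{for}\ r\ge r_0.
\end{equation}
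Below, $A$ is a positive power of a large number $n$. Constants may depend on the parameters $\ep,p,k$, but not on $n$.

\begin{prop}\label{prop:upper}
Let $\ep>0$ and $p\ge1$. For large $n$, with probability at least $1-n^{-p}$,
\[
T(v,v')\le\mu(v'-v)+n^\ep\mu(v'-v)^\alpha\qquad\text{for all}\ v,v'\in\Z^d\cap\{\mu\le n\}.
\]
\end{prop}

\begin{proof}
Since $p$ is arbitrary, a union bound reduces the claim to one pair $(0,y)$ with $0<\mu(y)\le2n$. Take $u=y/\mu(y)$, and choose $A$ so that $r_0=n^{\ep/2}$. Fix an integer $k\ge1$. We construct $k$ disjoint channels from near $0$ to near $y$.

As $d\ge2$, there is $z\ne0$ with $\ell(z)=0$. For $t\in[0,\mu(y)]$ and $1\le i\le k$, define
\[
r(t):=r_0+\frac{\min\{t,\mu(y)-t\}}{16Dk},\qquad z(t):=\frac{16D\,z}{\|z\|_{r(t)}},\qquad\xi_i(t):=[tu+iz(t)].
\]
By Lemma \ref{lem:norm} (ii),
\begin{equation}\label{eq:z}
k\|z(t')-z(t)\|_{r(t)}\le16Dk\,\frac{|r(t')-r(t)|}{r(t)}\le\frac{|t'-t|}{r(t)}.
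\end{equation}

The channels $U_i:=\bigcup_t(\xi_i(t)+DK_{r(t)})$ are disjoint. Indeed, suppose that $\xi_i(t)+DK_{r(t)}$ meets $\xi_{i'}(t')+DK_{r(t')}$, where $r(t')\le r(t)=:r$. Then $V:=(t-t')u+iz(t)-i'z(t')$ satisfies $\|V\|_r\le3D$. By \eqref{eq:r0}, $|t-t'|=|\ell(V)|\le6Dr$. With \eqref{eq:z}, this gives
\[
16D|i-i'|=\|(i-i')z(t)\|_r\le3D+6D+6D,
\]
so $i=i'$.

Let $t_0:=0$, let $R_l$ be the largest power of $L$ not exceeding $r(t_l)$, and let $t_{l+1}:=\min\{t_l+R_l,\mu(y)\}$. The numbers $r(t_l)$ increase geometrically on the first half of $[0,\mu(y)]$ and decrease geometrically on the second half. So $\mu(y)$ is reached in at most $C\log n$ steps. By \eqref{eq:z} and Lemma \ref{lem:norm} (ii),
\[
\|i(z(t_{l+1})-z(t_l))\|_{R_l}\le(t_{l+1}-t_l)/R_l\le1.
\]
By Lemma \ref{lem:norm} (i) and (iii), the increment $\xi_i(t_{l+1})-\xi_i(t_l)$ lies in $4K_{R_l}$ and has excess at most $3s(R_l)$. Now apply Lemma \ref{lem:conf} and Proposition \ref{prop:gate} (ii) to each step. Outside an event of probability $CA^{\alpha-1}\log n$, there is a path in $U_i$ from $\xi_i(0)$ to $\xi_i(\mu(y))$ with
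\[
\tau\le CA(r_0+\mu(y))^\alpha\log n\le Cn^{\ep/2}\mu(y)^\alpha\log n.
\]
The existence of such a path depends only on the edges in $U_i$. So all $k$ channels fail with probability at most $(CA^{\alpha-1}\log n)^k$, which is below any given power of $n$ if $k$ is large.

Finally, $|\xi_i(0)|+|\xi_i(\mu(y))-y|\le Cr_0$ by \eqref{eq:r0}. By (A4) and Markov's inequality, the probability that $\tau(0,\xi_i(0))+\tau(\xi_i(\mu(y)),y)>n^{3\ep/4}$ decays faster than any power of $n$. As $\tau(0,y)=T(0,y)-\mu(y)$, the claim follows.
\end{proof}

For the lower tail we need two classical facts. First, by \cite[Proposition 5.8]{K1}, there is $c_0>0$ such that
\begin{equation}\label{eq:ld}
\PP\big(T(0,y)\le c_0\mu(y)\big)\le C\exp(-c_0\mu(y))\qquad\text{for all}\ y\in\Z^d.
\end{equation}
Second, we use the van den Berg--Kesten inequality \cite{BK,K1}. Suppose that each path $\pi$ of a deterministic family of self-avoiding paths is given a threshold, and call $\pi$ cheap if $T(\pi)$ is below it. Then the probability that there are $k$ edge-disjoint cheap paths is at most the $k$-th power of the probability that there is one.

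\begin{prop}\label{prop:lower}
Let $0<\ep<1-\alpha$ and $p\ge1$. For large $n$ and all $y\in\Z^d$ with $\mu(y)\le n$,
\[
\PP\big(T(0,y)<\mu(y)-Cn^{\alpha+\ep}\big)\le n^{-p}.
\]
\end{prop}

\begin{proof}
Take $A=n^\ep$ and an integer $k\ge1$. Set
\[
\Lambda:=(k+1)^{1/\alpha},\quad r_j:=\Lambda^jr_0,\quad N_0:=\lceil2\Lambda/c_0\rceil+1,\quad N_1:=2\Lambda+N_0,
\]
and let $J$ be the first index with $r_J\ge n$. Call a pair $(v,v')$ \textit{$j$-bad} if
\[
\mu(v'-v)\le r_j\qquad\text{and}\qquad T(v,v')<\mu(v'-v)-s(r_j).
\]
No pair is $0$-bad. Call a $(j+1)$-bad pair $(v,v')$ \textit{minimal} if no $j$-bad pair starts within $\mu$-distance $N_0r_j$ of $v$. If $(0,y)$ is $J$-bad, then by descending through the scales we find a minimal bad pair within distance $Cn$ of $0$. There are at most $Cn^{2d}\log n$ choices for this pair and its level. Also $s(r_J)\le Cn^{\alpha+\ep}$. Since $k$ is arbitrary, it suffices to prove, for every $x\ne0$ and $j<J$, that
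\begin{equation}\label{eq:minimal}
\PP\big((0,x)\ \text{is a minimal $(j+1)$-bad pair}\big)\le CA^{(\alpha-1)k}.
\end{equation}

Take $u=x/\mu(x)$, $r=r_j$ and $s=s(r)$. Call a self-avoiding path $\pi$ cheap if its ends lie in $N_1K_r$ and $\tau(\pi)<-s/N_0$. We first show that
\begin{equation}\label{eq:cheap}
\PP(\text{there is a cheap path})\le CA^{\alpha-1}.
\end{equation}
Let $\theta:=1/(10N_0)$ and $b:=[2\theta ru]$. As in \eqref{eq:net}, the set $\Z^d\cap N_1K_r$ has a $\theta$-net for $\|\cdot\|_r$ with at most $C$ points. Apply Proposition \ref{prop:upper} with $n^2$ and $\ep/4$ in place of $n$ and $\ep$. Outside an event of probability $1/n$, all lattice points $v,v'\in(N_1+1)K_r$ satisfy
\[
\tau(v,v')\le e(v'-v)+Cn^{\ep/2}r^\alpha\le e(v'-v)+\theta s.
\]
Suppose that this holds and that a cheap path goes from $v$ to $v'$. Let $w,w'$ be net points within distance $\theta$ of $v,v'$. For large $n$, both $v-(w-b)$ and $(w'+b)-v'$ have the form $2\theta ru+z$ with $\|z\|_r\le2\theta$. Their excess is thus at most $2\theta s$, and
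\[
\tau(w-b,w'+b)<-s/N_0+6\theta s=-4\theta s.
\]
Since $m\ge0$, Lemma \ref{lem:mom} shows that this has probability at most $CA^{\alpha-1}$ for each pair $w,w'$. This proves \eqref{eq:cheap}.

Now suppose that $(0,x)$ is a minimal $(j+1)$-bad pair. Cut a geodesic from $0$ to $x$ at vertices $0=v_0,v_1,\dots,v_l=x$ so that $\mu(v_i-v_{i-1})\le r$ for all $i$, and $\mu(v_i-v_{i-1})\ge r/2$ for $i<l$. By \eqref{eq:ld}, outside an event of probability $Cn^{2d}\exp(-c_0r_0/2)$, every piece with index $i\le N_0$, $i<l$, takes time at least $c_0r/2$. As $T(0,x)<\Lambda r$, we then have $l\le N_0$. By minimality,
\[
\tau(v_{i-1},v_i)\ge e(v_i-v_{i-1})-s\ge-s\qquad\text{for all}\ i,
\]
while
\[
\sum_{i=1}^l\tau(v_{i-1},v_i)=\tau(0,x)<-s(\Lambda r)=-(k+1)s.
\]
It follows that $e(v_i)+e(x-v_i)\le N_0s$. Since $\|x\|_r\le\Lambda$, Lemma \ref{lem:norm} (iv) gives $v_i\in N_1K_r$ for all $i$. The pieces that are not cheap contribute at least $-s$ to the sum, so at least $k$ pieces are cheap. They are edge-disjoint. The van den Berg--Kesten inequality and \eqref{eq:cheap} now give \eqref{eq:minimal}.
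\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:exp} (ii)}]
Let $p\ge1$ and $0<\ep<1-\alpha$, and let $n:=\mu(x)$ be large. By Propositions \ref{prop:upper} and \ref{prop:lower}, we have $|T(0,x)-\mu(x)|\le Cn^{\alpha+\ep}$ outside an event of probability $2n^{-2p}$. By (A4), $\|T(0,x)-\mu(x)\|_{L^{2p}}\le Cn$. The Cauchy--Schwarz inequality gives
\[
\|T(0,x)-h(x)\|_{L^p}\le2\|T(0,x)-\mu(x)\|_{L^p}\le Cn^{\alpha+\ep}.
\]
Letting $\ep\downarrow0$ and $\alpha\downarrow\chi_1$, we obtain $\chi_p\le\chi_1$. Together with part (i), this gives $\chi_p=\chi_1=\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A}
K. S. Alexander,
\emph{Approximation of subadditive functions and convergence rates in limiting-shape results},
Ann. Probab., 25 (1997), 30--55.

\bibitem{AZ}
K. S. Alexander, N. Zygouras,
\emph{Subgaussian concentration and rates of convergence in directed polymers},
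Electron. J. Probab., 18 (2013), no. 5.

\bibitem{ADH1}
A. Auffinger, M. Damron, J. Hanson,
\emph{Rate of convergence of the mean for sub-additive ergodic sequences},
Adv. Math., 285 (2015), 138--181.

\bibitem{ADH2}
A. Auffinger, M. Damron, J. Hanson,
\emph{50 Years of First-Passage Percolation},
University Lecture Series, 68, Amer. Math. Soc., 2017.

\bibitem{BSS}
R. Basu, V. Sidoravicius, A. Sly,
\emph{Rotationally invariant first passage percolation: concentration and scaling relations},
arXiv:2312.14143.

\bibitem{BR}
M. Bena\"im, R. Rossignol,
\emph{Exponential concentration for first passage percolation through modified Poincar\'e inequalities},
Ann. Inst. Henri Poincar\'e Probab. Stat., 44 (2008), 544--573.

\bibitem{BKS}
I. Benjamini, G. Kalai, O. Schramm,
\emph{First passage percolation has sublinear distance variance},
Ann. Probab., 31 (2003), 1970--1978.

\bibitem{BK}
J. van den Berg, H. Kesten,
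\emph{Inequalities with applications to percolation and reliability},
J. Appl. Probab., 22 (1985), 556--569.

\bibitem{B}
D. Burago,
\emph{Periodic metrics},
Adv. Soviet Math., 9 (1992), 205--210.

\bibitem{Ch}
S. Chatterjee,
\emph{The universal relation between scaling exponents in first-passage percolation},
Ann. of Math., 177 (2013), 663--697.

\bibitem{Co}
W. Cooperman,
\emph{A near-optimal rate of periodic homogenization for convex Hamilton--Jacobi equations},
Arch. Ration. Mech. Anal., 245 (2022), 809--817.

\bibitem{CD}
J. T. Cox, R. Durrett,
\emph{Some limit theorems for percolation processes with necessary and sufficient conditions},
Ann. Probab., 9 (1981), 583--603.

\bibitem{DHS1}
M. Damron, J. Hanson, P. Sosoe,
\emph{Subdiffusive concentration in first-passage percolation},
Electron. J. Probab., 19 (2014), no. 109.

\bibitem{DHS2}
M. Damron, J. Hanson, P. Sosoe,
\emph{Sublinear variance in first-passage percolation for general distributions},
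Probab. Theory Related Fields, 163 (2015), 223--258.

\bibitem{DK}
M. Damron, N. Kubota,
\emph{Rate of convergence in first-passage percolation under low moments},
Stochastic Process. Appl., 126 (2016), 3065--3076.

\bibitem{DG}
J. Dhaene, M. J. Goovaerts,
\emph{Dependency of risks and stop-loss order},
ASTIN Bull., 26 (1996), 201--212.

\bibitem{HJMT}
Y. Han, W. Jing, H. Mitake, H. V. Tran,
\emph{Quantitative homogenization of state-constraint Hamilton--Jacobi equations on perforated domains and applications},
Arch. Ration. Mech. Anal., 249 (2025), article 18.

\bibitem{K1}
H. Kesten,
\emph{Aspects of first passage percolation},
\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV, Lecture Notes in Math., 1180, Springer, 1986, 125--264.

\bibitem{K2}
H. Kesten,
\emph{On the speed of convergence in first-passage percolation},
Ann. Appl. Probab., 3 (1993), 296--338.

\bibitem{MN}
H. Mitake, P. Ni,
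\emph{Quantitative homogenization of convex Hamilton--Jacobi equations with Neumann type boundary conditions},
arXiv:2501.12013.

\bibitem{Ta}
H. Tanaka,
\emph{An inequality for a functional of probability distributions and its application to Kac's one-dimensional model of a Maxwellian gas},
Z. Wahrsch. Verw. Gebiete, 27 (1973), 47--52.

\bibitem{Te}
R. Tessera,
\emph{Speed of convergence in first passage percolation and geodesicity of the average distance},
Ann. Inst. Henri Poincar\'e Probab. Stat., 54 (2018), 569--586.

\bibitem{TY}
H. V. Tran, Y. Yu,
\emph{Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations},
arXiv:2112.06896.

\end{thebibliography}
\end{document}
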